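\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\def\eps{\varepsilon}
\def\p{\partial}
\def\dif{{\mathrm d}}
\def\e{{\mathrm e}}
\def\mE{{\mathbb E}}\def\mI{{\mathbb I}}\def\mL{{\mathbb L}}
\def\mP{{\mathbb P}}\def\mR{{\mathbb R}}\def\mS{{\mathbb S}}
\def\mT{{\mathbb T}}\def\mU{{\mathbb U}}\def\mZ{{\mathbb Z}}
\def\sF{{\mathscr F}}\def\sL{{\mathscr L}}\def\sP{{\mathscr P}}
\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}\def\cK{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\<{\langle}\def\>{\rangle}
\def\geq{\geqslant}\def\leq{\leqslant}
\allowdisplaybreaks

\begin{document}

\title[Uniqueness and non-uniqueness of stable-like processes]
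{Uniqueness and non-uniqueness of stable-like processes:
the square Dini threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the martingale problem for the $\alpha$-stable-like operator
$$
\sL f(x)=\int_{\mR^d}[f(x+\sigma_xy)-f(x)-\sigma_xy^{(\alpha)}\cdot\nabla f(x)]\nu_x(\dif y),
$$
where $\nu_x$ may be singular and $\sigma$ is bounded, nondegenerate and uniformly
continuous. We prove well-posedness, with no restriction on the class of solutions,
whenever the modulus of continuity $\omega$ of $x\mapsto\nu_x$ satisfies
$\int_0^1\omega(r)^2r^{-1}\dif r<\infty$. This condition is exact: for $d\geq2$ and
every modulus violating it, there is such an operator with two martingale solutions
from every starting point. In every dimension, uniqueness also fails for $\sigma=\mI$
and a uniformly elliptic continuous kernel with modulus $C|\log r|^{-1/2}$.
This answers a question of Bass and Tang in the negative.
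\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a L\'evy process in $\mR^d$. The law of a solution of the stochastic
differential equation
\begin{align}\label{SDE}
\dif X_t=\sigma(X_{t-})\dif L_t,\quad X_0=x,
\end{align}
solves a martingale problem, and one would like to know how little regularity of the
coefficients is enough to determine it. For Brownian noise, Stroock and Varadhan
\cite{SV} showed that continuity and nondegeneracy suffice, while Nadirashvili
\cite{Na} showed that measurability does not when $d\geq3$. Bass and Chen \cite{BC}
proved that continuity still suffices for cylindrical stable noise.

When the intensity of the jumps depends on the position, the known theorems ask for
more than continuity. The model operator is
\begin{align}\label{Model}
\sL'f(x)=\int_{\mR^d}[f(x+y)-f(x)-y^{(\alpha)}\cdot\nabla f(x)]
\frac{\kappa(x,y)}{|y|^{d+\alpha}}\dif y,
\end{align}
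where $\alpha\in(0,2)$, $y^{(\alpha)}:=y1_{|y|\leq1}1_{\alpha=1}+y1_{\alpha>1}$, and
$\kappa$ lies between two positive constants. The martingale problem is well posed if
$\kappa$ is H\"older continuous in $x$ (Mikulevi\v cius and Pragarauskas \cite{MP};
see also \cite{CKP}), and Jin \cite{Jin}, who also allows a variable order, lowered
this to Dini continuity. Bass and Tang \cite{BT} assume instead that
$\kappa(x,y)(1+\log^+(1/|y|))^{1+\eta}$ is continuous in $x$, locally uniformly in $y$.
They leave open whether the logarithmic factor can be dropped, that is, whether the
Stroock--Varadhan theorem holds for \eqref{Model}.

On the analytic side, the $L^p$-theory of \eqref{Model} was developed for H\"older
kernels in \cite{MP,DJK}, and recently for Dini kernels by Ryu \cite{Ryu}. It fails for
some uniformly continuous kernels; see \cite{Ryu} and the reference given there.
Jiang and Xu \cite{JX} constructed a uniformly elliptic kernel with no integral
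Aleksandrov--Bakelman--Pucci estimate. These examples concern estimates rather than
uniqueness.

For possibly singular L\'evy measures, Chen and Zhang \cite{CZ} considered
\begin{align}\label{Gen}
\sL f(x)=\int_{\mR^d}[f(x+\sigma_xy)-f(x)-\sigma_xy^{(\alpha)}\cdot\nabla f(x)]\nu_x(\dif y)
\end{align}
with time dependent coefficients and measurable terms of lower order. They assume that
$\sigma$ is uniformly continuous and that $\nu_x$ is a H\"older function of $x$, or of a
uniformly continuous parameter $a_x\in\mR^m$. Their main theorem
\cite[Theorem 4.6]{CZ} gives exactly one martingale solution among those which satisfy
a Krylov estimate.

Our aim is to find the exact regularity of $x\mapsto\nu_x$ needed in this theorem.
Suppose that $|\nu_x-\nu_{x'}|\leq\omega(|x-x'|)\nu$ for an $\alpha$-stable measure
$\nu$. The answer is the square Dini condition
\begin{align}\label{D}
\int_0^1\frac{\omega(r)^2}{r}\dif r<\infty.\tag{\bf D}
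\end{align}
More precisely, we establish the following three points.
\begin{enumerate}[(i)]
\item Under \eqref{D} there is exactly one martingale solution, without any a priori
Krylov estimate (Theorem \ref{Main}). That estimate is a conclusion; for \eqref{Gen}
it holds for all $p>\frac d\alpha+1$. We keep the parameter $a$, so the theorem contains
that of \cite{CZ}. For \eqref{Model} it replaces the Dini condition by \eqref{D}.

\item For every $\omega$ violating \eqref{D}, there is an operator with no solution in
the Krylov class, and another with two solutions from every point
(Theorem \ref{Sharp}). The second has the form \eqref{Gen} when $d\geq2$; when $d=1$ it
uses a scalar parameter $a$.

\item Uniqueness fails for \eqref{Model}, in every dimension, with a continuous kernel
of modulus $C|\log r|^{-1/2}$ (Theorem \ref{Sharp}). This answers the question in
\cite{BT}. In particular, a modulus $O(|\log r|^{-\beta})$ guarantees uniqueness for
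\eqref{Model} if and only if $\beta>\frac12$.
\end{enumerate}
For the narrower class \eqref{Model} we do not claim that \eqref{D} is necessary for
uniqueness modulus by modulus. Nor do we discuss pathwise uniqueness for \eqref{SDE}.

Several ingredients are borrowed. Condition \eqref{D} is the one found by Coifman and
Meyer \cite{CM} for the $L^p$-boundedness of pseudo-differential operators with symbols
smooth in the frequency variable, and Lemma \ref{LeCM} is a version of their treatment
of elementary symbols. Our symbols are not smooth, and we reduce them to elementary
ones by a sampling formula. The proof of the Krylov estimate uses the absorption scheme
of \cite{SV}, with the time discretization replaced by band-limited test functions. The
counterexamples use Riesz products (see \cite[Chapter V]{Zy}). Oscillations at
successively smaller jump sizes were used in \cite{JX} to concentrate a periodic
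invariant density, and two solutions arise from two approximations of one operator in
\cite{Na}. Here a Riesz product and the Lebesgue measure are made to solve the same
adjoint equation exactly.

Section 2 collects the estimates from harmonic analysis. Section 3 treats the parabolic
equation by freezing the coefficients. Section 4 contains the Krylov estimate and the
well-posedness theorem, and Section 5 the counterexamples.

\medskip

Convention: $C$ is a constant that may vary from line to line, and $A\preceq B$ stands
for $A\leq CB$. We write $D_r(x)$ for a closed ball, $D_r:=D_r(0)$ and
$\<x\>:=1+|x|$. The \emph{spectrum} of a function is the support of its Fourier
transform. A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on
$[0,\infty)$ with $\omega(0)=0$. Thus \eqref{D} is equivalent to
$\sum_{j\geq0}\omega(q^{-j})^2<\infty$, for any $q>1$.

\section{Preliminaries}

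Fix $\alpha\in(0,2)$. For $p\in(1,\infty)$, let $H^{\beta,p}$ be the Bessel potential
space with norm $\|\cdot\|_{\beta,p}$, and let $H^{\infty,p}:=\cap_\beta H^{\beta,p}$.
Functions in $H^{\infty,p}$ are bounded together with all their derivatives.

\subsection{Band-limited functions}
Let $\chi$ be a smooth radial function equal to $1$ on $D_1$ and to $0$ outside $D_2$.
Let $S_j$, $j\in\mZ$, be the Fourier multiplier $\chi(2^{-j}\xi)$, and put
$\Delta_0:=S_0$ and $\Delta_j:=S_j-S_{j-1}$ for $j\geq1$. For $u\in H^{\infty,p}$ set
$$
u_{j,n}(x):=2^{j\alpha}\Delta_ju(x+2^{-j}n),\qquad j\geq0,\ n\in\mZ^d.
$$
Fix a Schwartz function $\vartheta$ with $\hat\vartheta=1$ on $D_{5/2}$ and
$\hat\vartheta=0$ outside $D_3$. By Poisson's summation formula,
$g(w)=\sum_n\vartheta(w-n)g(n)$ for Schwartz functions $g$ with spectrum in $D_{5/2}$.
This extends to bounded $g$ with spectrum in $D_2$: apply it to
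$g(w)\check\chi(\eps w)$ and let $\eps\to0$ (we take $\chi\geq0$, so that
$\check\chi(0)\neq0$). Therefore
\begin{align}\label{Samp}
2^{j\alpha}\Delta_ju(x+2^{-j}w)=\sum_{n\in\mZ^d}\vartheta(w-n)u_{j,n}(x),
\end{align}
and the series can be differentiated in $w$.

Convolving $\<x\>^{-d-1}$ with a nonnegative Schwartz function with spectrum in $D_1$
and normalizing, we obtain a probability density $\rho$ which is comparable to
$\<x\>^{-d-1}$ and has spectrum in $D_1$. Put $\rho_N(x):=2^{Nd}\rho(2^Nx)$. If $g$ is
bounded with spectrum in $D_{2^{N+1}}$, then $g=S_{N+2}g$, so $G=|g|$ satisfies
\begin{align}\label{Sub}
G\leq C_*\,\rho_N*G,
\end{align}
where $C_*$ depends only on $d$.

\begin{definition}
A Borel function $G\geq0$ is called $u$-regular if \eqref{Sub} holds everywhere for each
integer $N\geq0$ such that $u$ has spectrum in $D_{2^N}$.
\end{definition}

The class of $u$-regular functions is stable under translations, countable suprema,
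positive linear combinations and integrals and, by Minkowski's inequality,
$\ell^2$-norms. For instance, for $\gamma\in(0,\alpha)\setminus\{1\}$ the following
function is $u$-regular:
$$
\Lambda_\gamma u(x):=|u(x)|+1_{\gamma>1}|\nabla u(x)|
+\sup_{y\neq0}\frac{|u(x+y)-u(x)-1_{\gamma>1}y\cdot\nabla u(x)|}{|y|^\gamma}.
$$
The next bound is known (cf. \cite[Lemma 2.4]{CZ}) and follows quickly from
\eqref{Samp}.

\begin{lemma}\label{LeLow}
If $p>\frac d\gamma\vee1$, then
$\|\Lambda_\gamma u\|_p\leq\eps\|u\|_{\alpha,p}+C_\eps\|u\|_p$ for all $\eps>0$ and
$u\in H^{\infty,p}$.
\end{lemma}
\begin{proof}
Taylor's formula for $|w|\leq1$ and the decay of $\vartheta$ for $|w|>1$ give
$$
\sum_n\<n\>^\gamma|\vartheta(w-n)-\vartheta(-n)-1_{\gamma>1}w\cdot\nabla\vartheta(-n)|
\preceq|w|^\gamma.
$$
By \eqref{Samp}, the supremum in $\Lambda_\gamma u(x)$ is at most
$C\sum_j2^{j\gamma}\sup_n\<n\>^{-\gamma}|\Delta_ju(x+2^{-j}n)|$. Since $\gamma p>d$, we
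get $\|\Lambda_\gamma u\|_p\preceq\sum_j2^{j\gamma}\|\Delta_ju\|_p$. It remains to use
$\|\Delta_ju\|_p\preceq\|u\|_p\wedge(2^{-j\alpha}\|u\|_{\alpha,p})$.
\end{proof}

\subsection{$L^p$-estimate of elementary symbols}
Let $\cS_nu:=(\sum_{j\geq0}|u_{j,n}|^2)^{1/2}$. The logarithmic growth of such shifted
square functions is well known (see \cite{Mu}); we recall the argument.

\begin{lemma}\label{LeSq}
For $p\in(1,\infty)$ we have $\|\cS_nu\|_p\preceq\log(2+|n|)\|u\|_{\alpha,p}$.
\end{lemma}
\begin{proof}
The term $j=0$ is trivial. For $j\geq1$ we have
$u_{j,n}=\Psi^n_j*(-\Delta)^{\alpha/2}u$, where $\Psi^n_j(x):=2^{jd}\Psi(2^jx+n)$ and
$\hat\Psi(\xi):=|\xi|^{-\alpha}(\chi(\xi)-\chi(2\xi))$. By Plancherel's theorem,
$f\mapsto(\Psi^n_j*f)_j$ is bounded from $L^2$ to $L^2(\ell^2)$ uniformly in $n$.
Moreover, for $y\neq0$,
$$
\sum_j\int_{|x|>2|y|}|\Psi^n_j(x-y)-\Psi^n_j(x)|\dif x
\preceq\sum_j\min\Big(2^j|y|,1,\frac{\<n\>}{2^j|y|}\Big)\preceq\log(2+|n|).
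$$
The vector-valued Calder\'on--Zygmund theorem \cite[Chapter I]{Ste} now applies.
\end{proof}

\begin{lemma}\label{LeCM}
Let $U\subset\mR^m$ be a closed ball with centre $a_0$ and radius $\eta\geq0$, let
$\gamma_0\in(0,1)$ and $p>\frac m{\gamma_0}\vee1$, and let $\omega_1$ be a modulus with
$[\omega_1]^2:=\sum_{j\geq0}\omega_1(2^{-j})^2<\infty$. Suppose that
$k_j:\mR^d\times U\to\mR$, $j\geq0$, satisfy
$$
|k_j|\leq\eps,\qquad|k_j(x,a)-k_j(x',a')|\leq\omega_1(|x-x'|)+K|a-a'|^{\gamma_0}.
$$
Then for $u\in H^{\infty,p}$ and $n\in\mZ^d$ there is a $u$-regular function $G_n$ with
\begin{gather*}
\sup_{a\in U}\Big|\sum_jk_j(x,a)u_{j,n}(x)\Big|\leq G_n(x),\quad x\in\mR^d,\\
\|G_n\|_p\leq C(\eps+K\eta^{\gamma_0}+[\omega_1])\log(2+|n|)\|u\|_{\alpha,p},
\end{gather*}
where $C$ depends only on $d,\alpha,p,m,\gamma_0$.
\end{lemma}
\begin{proof}
Put $P^a:=\sum_j(S_{j-3}k_j(\cdot,a))u_{j,n}$. The series converges uniformly and is
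continuous in $a$. By concavity,
$\|k_j(\cdot,a)-S_{j-3}k_j(\cdot,a)\|_\infty\leq C_1\omega_1(2^{-j})$. By the
Cauchy--Schwarz inequality, the pointwise bound thus holds with
$$
G_n:=\sup_{a\in U}|P^a|+C_1[\omega_1]\cS_nu.
$$
If $u$ has spectrum in $D_{2^N}$, only the terms $j\leq N+1$ occur, and $P^a$ has
spectrum in $D_{2^{N+1}}$. Hence $G_n$ is $u$-regular.

For $j\geq1$, the $j$th term of $P^a$ has spectrum in
$\{2^{j-2}\leq|\xi|\leq2^{j+2}\}$. The Littlewood--Paley inequality gives
$$
\|P^{a_0}\|_p\preceq\eps\|\cS_nu\|_p,\qquad
\|P^a-P^{a'}\|_p\preceq K|a-a'|^{\gamma_0}\|\cS_nu\|_p.
$$
Since $p\gamma_0>m$, the Garsia--Rodemich--Rumsey inequality, in the form
\cite[Lemma 2.2]{CZ}, yields
$$
\Big\|\sup_{a\in U}|P^a-P^{a_0}|\Big\|_p\preceq\eta^{\gamma_0}
\sup_{a\neq a'}\frac{\|P^a-P^{a'}\|_p}{|a-a'|^{\gamma_0}}
\preceq K\eta^{\gamma_0}\|\cS_nu\|_p.
$$
We conclude by Lemma \ref{LeSq}.
\end{proof}

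\section{$L^p$-estimates for the nonlocal parabolic equation}

Fix an integer $m\geq0$ and an $\alpha$-stable measure
$$
\nu(\Gamma)=\int_0^\infty\!\!\int_{\mS^{d-1}}1_\Gamma(r\theta)\Sigma(\dif\theta)
\frac{\dif r}{r^{1+\alpha}},
$$
where $\Sigma$ is any finite measure on the sphere. Let
$\sigma_{t,x}\in\mR^{d\times d}$, $b_{t,x}\in\mR^d$, $a_{t,x}\in\mR^m$ and
$\kappa(t,x,a,y)$ be Borel functions, and put
$$
\nu_{t,x}(\dif y):=\kappa(t,x,a_{t,x},y)\nu(\dif y).
$$
When $m=0$ there is no parameter $a$. The operator frozen at $z$ is
$\sL_{t,z}:=A_{t,z}+B_{t,z}$, where
\begin{align*}
A_{t,z}u(x)&:=\int[u(x+\sigma_{t,z}y)-u(x)-\sigma_{t,z}y^{(\alpha)}\cdot\nabla u(x)]
\nu_{t,z}(\dif y)+1_{\alpha=1}b_{t,z}\cdot\nabla u(x),\\
B_{t,z}u(x)&:=\int[u(x+y)-u(x)-1_{\alpha>1}1_{|y|\leq1}y\cdot\nabla u(x)]
\bar\nu_{t,z}(\dif y)+1_{\alpha>1}\bar b_{t,z}\cdot\nabla u(x).
\end{align*}
We study $\sL_tu(x):=\sL_{t,x}u(x)$, and define $A_t$ and $B_t$ in the same way. Our
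hypotheses involve a constant $K\geq1$.

\begin{enumerate}
\item[{\bf (H$_A^\omega$)}] We have $0\leq\kappa\leq K$ and $|\sigma|,|b|\leq K$. For a
modulus $\omega$ and some $\gamma_0\in(0,1)$,
$$
|\kappa(t,x,a,y)-\kappa(t,x',a',y)|\leq\omega(|x-x'|)+K|a-a'|^{\gamma_0}.
$$
As $\delta\to0$,
$$
\hbar(\delta):=\sup_{t,\,|x-x'|\leq\delta}
\big(|\sigma_{t,x}-\sigma_{t,x'}|+|a_{t,x}-a_{t,x'}|+|b_{t,x}-b_{t,x'}|\big)\to0.
$$
Finally, for all $t,x,\xi$ and $0<r<R<\infty$,
\begin{align}\label{ND}
\int(1-\cos(\xi\cdot\sigma_{t,x}y))\nu_{t,x}(\dif y)\geq\frac{|\xi|^\alpha}K,\qquad
1_{\alpha=1}\int_{r<|y|<R}y\,\nu_{t,x}(\dif y)=0.
\end{align}

\item[{\bf (H$_B$)}] $\bar b$ is Borel, $\bar\nu$ is a signed Borel kernel, and for some
$0<\beta_0<\beta<\alpha$ with $\beta_0<1$,
$$
|\bar b_{t,x}|+\int(|y|^\beta\wedge|y|^{\beta_0})|\bar\nu_{t,x}|(\dif y)\leq K.
$$
The total jump kernel $\Pi_{t,x}:=\nu_{t,x}\circ\sigma_{t,x}^{-1}+\bar\nu_{t,x}$ is
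nonnegative.
\end{enumerate}

\begin{remark}\rm
The setting of \cite[Section 4]{CZ} falls under the case $\omega=0$. There
$\nu_1\leq\nu_{t,a}\leq\nu_2$ and $|\nu_{t,a}-\nu_{t,a'}|\leq|a-a'|^{\gamma_0}\nu_3$,
with nondegenerate $\alpha$-stable measures $\nu_i$. Take $\nu=\nu_2+\nu_3$, choose the
densities $\kappa$ for rational $a$, and extend them by continuity. The lower bound in
\eqref{ND} is \cite[Lemma 2.7]{CZ}. The lower order kernel of \cite{CZ} is the image
under a bounded matrix of a kernel dominated by an $\bar\alpha$-stable measure,
$\bar\alpha<\alpha$, so one may take $\beta_0<\bar\alpha<\beta$. The different
truncations only alter $b$ and $\bar b$. The condition $\Pi\geq0$ is the positive
maximum principle, which is implicit in \cite{CZ}.
\end{remark}

Put
$$
p_0:=\Big(\frac d\alpha+1\Big)\vee\frac m{\gamma_0}.
$$
Given $p>p_0$, we fix $\gamma\in(\beta\vee\frac dp,\alpha)$, with $\gamma>1$ if
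$\alpha>1$. By {\bf (H$_B$)}, for all $t$ and $z$,
\begin{align}\label{EB}
|B_{t,z}u|\preceq\Lambda_\gamma u+\min\big(\|u\|_\infty,\Lambda_{\beta_0}u\big).
\end{align}
Let $\mL^p(s,T):=L^p([s,T]\times\mR^d)$. Let $\mU(s,T)$ be the set of functions
$u(t)=\int_t^Tv(r)\dif r$, $t\in[s,T]$, where $v$ is measurable and
$\sup_r\|v(r)\|_{k,p}<\infty$ for every $k$. This section leads to the following
statement.

\begin{theorem}\label{Dense}
Assume {\bf (H$_A^\omega$)}, {\bf (H$_B$)} and \eqref{D}, and let
$p>p_0\vee\frac d{\beta_0}$. There is $h_1>0$ such that, whenever $0<T-s\leq h_1$, the
set $\{(\p_t+\sL_t)u:u\in\mU(s,T)\}$ contains a dense subset of $\mL^p(s,T)$.
\end{theorem}

\subsection{Coefficients independent of $x$}
Fix $x_0$, and define $\psi_t$ by
$A_{t,x_0}\e^{\mathrm i\xi\cdot x}=-\psi_t(\xi)\e^{\mathrm i\xi\cdot x}$. For $t<r$, let
$q_{t,r}$ be the density of the infinitely divisible law with characteristic function
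$\exp(-\int_t^r\psi_v\dif v)$. If $\sup_r\|f(r)\|_{k,p}<\infty$ for all $k$, then
$$
u(t,x)=R^{x_0}f(t,x):=\int_t^T\!\!\int f(r,x+y)q_{t,r}(y)\dif y\dif r
$$
belongs to $\mU(s,T)$ and solves $\p_tu+A_{t,x_0}u=-f$. The next lemma is essentially
known (see \cite{Zh}, \cite[Theorem 3.3]{CZ} and \cite{DR}). We include a proof under
\eqref{ND}.

\begin{lemma}\label{LeCon}
Let $p>\frac d\alpha+1$ and $\theta:=1-\frac1p-\frac d{\alpha p}$. With
$\mL^p=\mL^p(s,T)$ and $C$ independent of $x_0,s,T$, we have
$$
\|u\|_{\mL^p}\leq(T-s)\|f\|_{\mL^p},\quad
\|(-\Delta)^{\alpha/2}u\|_{\mL^p}\leq C\|f\|_{\mL^p},\quad
\|u\|_\infty\leq C(T-s)^\theta\|f\|_{\mL^p}.
$$
\end{lemma}
\begin{proof}
The first bound is Minkowski's inequality. Suppose that $r-t=1$, and separate the jumps
with $|y|>1$. Then $q_{t,r}$ is the convolution of a compound Poisson law, whose moment
of order $\alpha/2$ is uniformly bounded, with a law whose characteristic function
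$\e^{-\tilde\psi}$ satisfies $\mathrm{Re}\,\tilde\psi\geq|\xi|^\alpha/K-C$ and
$|\nabla^k\tilde\psi|\leq C_k\<\xi\>$ for $k\geq1$. The density of the second law stays
in a bounded subset of the Schwartz space. Hence $\|q_{t,r}\|_\infty\leq C$, and
$\cK_{t,r}:=(-\Delta)^{\alpha/2}q_{t,r}$ satisfies
$\int\<y\>^{\alpha/2}|\nabla^k\cK_{t,r}|\dif y\leq C_k$ for $k\geq0$.

The assumptions on the frozen operator are invariant under
$(t,x)\mapsto(c^\alpha t,cx)$; for $\alpha=1$ this uses the cancellation in \eqref{ND}.
So for any $\tau=r-t>0$ we have $\|q_{t,r}\|_{p'}\preceq\tau^{-d/(\alpha p)}$, which
gives the third bound by H\"older's inequality. We also obtain
$$
\int|y|^{\alpha/2}|\cK_{t,r}|\dif y\preceq\tau^{-\frac12},\quad
\|\nabla^k\cK_{t,r}\|_1\preceq\tau^{-1-\frac k\alpha},\quad
\|\p_t\cK_{t,r}\|_1+\|\p_r\cK_{t,r}\|_1\preceq\tau^{-2}.
$$
For the last estimate, note that $\p_t\cK_{t,r}=-A^*_{t,x_0}\cK_{t,r}$,
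$\p_r\cK_{t,r}=A^*_{r,x_0}\cK_{t,r}$, and
$\|A^*_{v,x_0}g\|_1\preceq\sum_{k=0}^2\tau^{k/\alpha-1}\|\nabla^kg\|_1$.

Extend $f$ by zero and put $\psi_t=\psi_0$ for $t<0$. The map
$f\mapsto(-\Delta)^{\alpha/2}u$ has kernel $1_{r>t}\cK_{t,r}(y-x)$. It is bounded on
$L^2(\mR^{1+d})$ by Plancherel's theorem in $x$, \eqref{ND} and Young's inequality in
$t$. Let $|t-t'|\leq\eps^\alpha$ and $|x-x'|\leq\eps$. Outside the set
$\{|r-t|\leq2\eps^\alpha,|y-x|\leq2\eps\}$, the $L^1(\dif r\dif y)$-norm of the
difference of the kernels at $(t,x)$ and $(t',x')$ is at most
$$
C\eps^{-\alpha/2}\int_0^{3\eps^\alpha}\tau^{-1/2}\dif\tau
+C\int_{\eps^\alpha}^\infty\big(\eps\tau^{-1-1/\alpha}+\eps^\alpha\tau^{-2}\big)\dif\tau
\leq C.
$$
The same holds for the transposed kernel. These are H\"ormander's conditions for
parabolic balls, so the second bound follows from the Calder\'on--Zygmund theorem
\cite[Chapter I, \S5]{Ste}.
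\end{proof}

By Lemmas \ref{LeLow} and \ref{LeCon}, for $\gamma'\in(\frac dp,\alpha)\setminus\{1\}$
and $T-s\leq h$,
\begin{align}\label{Small}
\|\Lambda_{\gamma'}R^{x_0}f\|_{\mL^p}\leq\ell_1(h)\|f\|_{\mL^p},\qquad
\lim_{h\to0}\ell_1(h)=0.
\end{align}

\subsection{Freezing the coefficients}
The following lemma is the only place where \eqref{D} enters.

\begin{lemma}\label{LeFr}
Assume {\bf (H$_A^\omega$)} and \eqref{D}, and let $p>p_0$. There is a function $\ell$
with $\ell(\delta)\to0$ as $\delta\to0$ such that, for all $t,x_0,\delta$ and
$u\in H^{\infty,p}$, some $u$-regular function $G=G^\delta_{t,x_0}u$ satisfies
$$
|A_tu-A_{t,x_0}u|\leq G\ \text{ on }D_\delta(x_0),\qquad
\|G\|_p\leq\ell(\delta)\|u\|_{\alpha,p}.
$$
\end{lemma}
\begin{proof}
We suppress $t$ and put $\eta:=\hbar(\delta)$. For matrices $Q,Q'$ of norm at most $K$,
set
\begin{gather*}
c_n(Q,z):=\vartheta(Qz-n)-\vartheta(-n)-Qz^{(\alpha)}\cdot\nabla\vartheta(-n),\\
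W(z):=\sup_Q\sum_n\<n\>^\gamma|c_n(Q,z)|,\quad
W_\eta(z):=\sup_{|Q-Q'|\leq\eta}\sum_n\<n\>^\gamma|c_n(Q,z)-c_n(Q',z)|.
\end{gather*}
For $|z|\leq1$, Taylor's formula gives $W(z)\preceq|z|$ if $\alpha<1$ and
$W(z)\preceq|z|^2$ if $\alpha\geq1$. For $|z|>1$ we have $W(z)\preceq|z|^\gamma$. Thus
$W\in L^1(\nu)$. Since $W_\eta\leq2W$ and $W_\eta(z)\preceq\eta\<z\>^{1+\gamma}$, we get
$\int W_\eta\dif\nu\to0$ as $\eta\to0$.

In the integral defining $A_{x'}\Delta_ju(x)$, substitute $y=2^{-j}z$ and use
\eqref{Samp}. When $\alpha=1$, first move the truncation to $|y|\leq2^{-j}$ by
\eqref{ND}. By the scaling of $\nu$, summation over $j$ gives
\begin{align}\label{Exp}
\begin{split}
A_{x'}u(x)&=\int\sum_nc_n(\sigma_{x'},z)\sum_j\kappa(x',a_{x'},2^{-j}z)u_{j,n}(x)\,
\nu(\dif z)\\
&\quad+1_{\alpha=1}b_{x'}\cdot\nabla u(x).
\end{split}
\end{align}
Everything converges absolutely, because $\sum_j2^{j\alpha}\|\Delta_ju\|_\infty<\infty$.

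Let $x^*$ be the point of $D_\delta(x_0)$ nearest to $x$. For each $z$, apply
Lemma \ref{LeCM} on the ball $U$ with centre $a_{x_0}$ and radius $\eta$ to
$$
k_j(x,a):=\kappa(x^*,a,2^{-j}z)-\kappa(x_0,a_{x_0},2^{-j}z),
$$
and call the resulting function $G^z_n$. Here $\eps=\omega(\delta)+K\eta^{\gamma_0}$ and
$\omega_1(r)=\omega(r\wedge2\delta)$. By \eqref{D} and dominated convergence,
$[\omega_1]\to0$ as $\delta\to0$. Apply the same lemma, with radius $0$, $\eps=K$ and
$\omega_1=0$, to the constants $k_j=\kappa(x_0,a_{x_0},2^{-j}z)$, and call the result
$\bar G^z_n$. Subtracting \eqref{Exp} with $x'=x_0$ from \eqref{Exp} with $x'=x$, we see
that the pointwise bound holds with the $u$-regular function
$$
G:=\int\Big[W(z)\sup_n\frac{G^z_n}{\<n\>^\gamma}
+W_\eta(z)\sup_n\frac{\bar G^z_n}{\<n\>^\gamma}\Big]\nu(\dif z)
+1_{\alpha=1}\eta|\nabla u|.
$$
Since $\sum_n\<n\>^{-\gamma p}\log^p(2+|n|)<\infty$, Minkowski's inequality gives
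$$
\|G\|_p\preceq\Big(\omega(\delta)+\eta^{\gamma_0}+[\omega(\cdot\wedge2\delta)]
+\int W_\eta\dif\nu+\eta\Big)\|u\|_{\alpha,p}.\qedhere
$$
\end{proof}

The formula for $G$ shows that it is jointly measurable in all parameters on which $u$
depends measurably.

\subsection{Proof of Theorem \ref{Dense}}
Choose a lattice $(x_i)$ and translates $\zeta_i$ of one smooth function such that
$\zeta_i$ is supported in $D_\delta(x_i)$, $\sum_i\zeta_i^2=1$, and the overlap of the
supports is bounded in terms of $d$. For $f\in C_c^\infty((s,T)\times\mR^d)$ put
$$
u_i:=R^{x_i}(\zeta_if),\qquad u:=\sum_i\zeta_iu_i\in\mU(s,T),\qquad
\cE f:=f+(\p_t+\sL_t)u.
$$
The sum is finite, and the product rule gives
\begin{align*}
\cE f&=\sum_i\zeta_i(A_t-A_{t,x_i})u_i+\sum_i\big(\zeta_iB_tu_i+u_i\sL_t\zeta_i\big)\\
&\quad+\sum_i\int(\zeta_i(x+y)-\zeta_i(x))(u_i(x+y)-u_i(x))\Pi_{t,x}(\dif y).
\end{align*}
The functions $\sum_i\pm\zeta_i$ are bounded in $C_b^2$, uniformly in the signs. Hence
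$\sum_i|\sL_t\zeta_i|\leq C_\delta$ and
$\sum_i|\zeta_i(x+y)-\zeta_i(x)|\leq C_\delta(|y|\wedge1)$. We bound
$|u_i(x+y)-u_i(x)|$ by $|y|^{\gamma\wedge1}\Lambda_\gamma u_i(x)$ for $|y|\leq1$, and by
$|y|^{\beta_0}\Lambda_{\beta_0}u_i(x)$ for $|y|>1$. Since
$1+(\gamma\wedge1)>\alpha>\beta_0$, this and \eqref{EB} give
$$
|\cE f|\leq\sum_i|\zeta_i|G^\delta_{t,x_i}u_i
+C_\delta\sup_i\big(\Lambda_\gamma u_i+\Lambda_{\beta_0}u_i\big).
$$
By the bounded overlap, Lemmas \ref{LeCon} and \ref{LeFr}, and \eqref{Small}, for
$T-s\leq h_1\leq1$,
$$
\|\cE f\|_{\mL^p}\leq\big(C\ell(\delta)+C_\delta\ell_1(h_1)\big)
\Big(\sum_i\|\zeta_if\|^p_{\mL^p}\Big)^{1/p},
$$
with $C$ independent of $\delta$. The last factor is at most $C\|f\|_{\mL^p}$. Choosing
first $\delta$ and then $h_1$, we obtain
$\|\cE f\|_{\mL^p}\leq\frac12\|f\|_{\mL^p}$. So $\cE-\mathrm{Id}$ extends to an
isomorphism of $\mL^p(s,T)$. It therefore maps $C_c^\infty$ onto a dense set, and
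$(\cE-\mathrm{Id})f=(\p_t+\sL_t)u$.\qed

\section{Uniqueness of martingale solutions}

Let $X$ be the coordinate process on the Skorokhod space $D(\mR_+;\mR^d)$, with natural
filtration $(\sF_t)$.

\begin{definition}
We write $\mP\in\Gamma^\sL_{s,x}$, and call $\mP$ a martingale solution, if $X_t=x$ for
$t\leq s$ almost surely and $\varphi(X_t)-\int_s^t\sL_r\varphi(X_r)\dif r$, $t\geq s$, is
a $\mP$-martingale for every $\varphi\in C_c^\infty(\mR^d)$.
\end{definition}

We use the following standard facts (see \cite{St}, \cite[Chapters 3 and 4]{EK} and
\cite[Chapter IX]{JS}). They hold for any L\'evy-type operator without diffusion part,
with Borel coefficients and jump kernel $\Pi\geq0$, whose drift (relative to a
continuous truncation) and $\int(|y|^2\wedge|y|^{\beta_0})\Pi_{t,x}(\dif y)$ are bounded
by a constant $K'$.
\begin{enumerate}[(S1)]
\item The martingale property extends to $\varphi\in C_b^\infty$ and, with $\p_r+\sL_r$
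in place of $\sL_r$, to $\mU(s,T)$. Given $\sF_\tau$, with $\tau\geq s$ a bounded
stopping time, the path after $\tau$ is almost surely a martingale solution starting
from $(\tau,X_\tau)$.
\item We have $\mP(\sup_{s\leq t\leq s+h}|X_t-x|\geq\delta)\leq C(\delta,K')h$. For fixed
$K',s,x$, the solutions for all such operators form a tight family, whose limit points
have no fixed time of discontinuity.
\item A solution exists if the drift and $\int g\,\dif\Pi_{t,x}$ are continuous in $x$
for every bounded continuous $g$ with $g(y)=O(|y|^2)$ \cite[Theorem IX.2.31]{JS}.
\end{enumerate}

For the existence proof we also need averaged operators. For a probability measure
$\varpi$ on $\mR^d$, put
$$
\sL^\varpi_tu(x):=\int\sL_{t,x-z}u(x)\varpi(\dif z).
$$
The Dirac mass at $0$ gives back $\sL$.

\begin{theorem}\label{Kry}
Assume {\bf (H$_A^\omega$)}, {\bf (H$_B$)} and \eqref{D}, and let $p>p_0$. There are
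$\delta,C>0$ such that, for every $\varpi$ supported in $D_\delta$, every
$\mP\in\Gamma^{\sL^\varpi}_{s,x}$, all $s\leq t_1<t_2\leq t_1+1$ and all Borel $f$,
\begin{align}\label{EK}
\mE\Big(\int_{t_1}^{t_2}|f(t,X_t)|\dif t\,\Big|\,\sF_{t_1}\Big)
\leq C(t_2-t_1)^{1-\frac1p-\frac d{\alpha p}}\|f\|_{\mL^p(t_1,t_2)}.
\end{align}
\end{theorem}
\begin{proof}
There are two steps.

(1) Let $\mP\in\Gamma^{\sL^\varpi}_{s,x_0}$ and $s<T\leq s+h$, where $\delta$ and
$h\leq1$ will be chosen below. Write $\mL^p=\mL^p(s,T)$, and define
\begin{gather*}
\tau:=T\wedge\inf\{t\geq s:|X_t-x_0|\vee|X_{t-}-x_0|\geq\delta\},\\
\mu(F):=\mE\int_s^\tau F(t,X_t)\dif t,\qquad
\mu_N(t,y):=\mE\big[1_{t<\tau}\rho_N(X_t-y)\big].
\end{gather*}
Then $\mu(\rho_N*F)=\iint F\mu_N$, the convolution being in space. Since $\mu_N$ is
bounded and integrable, $\|\mu_N\|_{\mL^{p'}}<\infty$.

Let $f\in C_c^\infty((s,T)\times\mR^d)$ and $u:=R^{x_0}(\rho_N*f)$. Each $u(t)$ has
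spectrum in $D_{2^N}$. With $u^z:=u(t,\cdot+z)$ we have
$$
(A_{t,x-z}-A_{t,x_0})u(t,x)=(A_t-A_{t,x_0})u^z(x-z).
$$
By Lemma \ref{LeFr} and \eqref{EB}, it follows that
$|\sL^\varpi_tu-A_{t,x_0}u|\leq G+C\|u\|_\infty$ on $D_\delta(x_0)$, where
$$
G(t,x):=\int(G^{2\delta}_{t,x_0}u^z)(x-z)\varpi(\dif z)+C\Lambda_\gamma u(t,x).
$$
By Lemmas \ref{LeCon} and \ref{LeFr} and \eqref{Small}, we can fix $\delta$ and $h$,
independently of $N,s,x_0,\varpi$ and $f$, so that
$\|G\|_{\mL^p}\leq\|f\|_{\mL^p}/(2C_*)$. Each $G(t)$ is $u(t)$-regular and so satisfies
\eqref{Sub}. Therefore
$$
\mu(G)\leq C_*\mu(\rho_N*G)=C_*\iint G\mu_N
\leq\tfrac12\|f\|_{\mL^p}\|\mu_N\|_{\mL^{p'}}.
$$
On the other hand, (S1) gives
$$
\iint f\mu_N=\mu(\rho_N*f)
=u(s,x_0)-\mE u(\tau,X_\tau)+\mu\big(\sL^\varpi_tu-A_{t,x_0}u\big).
$$
With $\theta$ as in Lemma \ref{LeCon}, we obtain
$$
\Big|\iint f\mu_N\Big|
\leq\Big(C(T-s)^\theta+\tfrac12\|\mu_N\|_{\mL^{p'}}\Big)\|f\|_{\mL^p}.
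$$
Taking the supremum over $f$ yields $\|\mu_N\|_{\mL^{p'}}\leq2C(T-s)^\theta$. Letting
$N\to\infty$, we find that $\mu$ has a density obeying the same bound.

(2) By (S2) we may decrease $h$ so that $C(\delta,K')h\leq\frac12$. By (S1) we may
assume that $t_1=s$. Put $\tau_0:=s$ and
$$
\tau_{k+1}:=(\tau_k+h)\wedge
\inf\{t>\tau_k:|X_t-X_{\tau_k}|\vee|X_{t-}-X_{\tau_k}|\geq\delta\}.
$$
Then $\mE\e^{-(\tau_k-s)}\leq(\frac{1+\e^{-h}}2)^k$, so that
$\sum_k\mP(\tau_k<t_2)\leq C$. Conditioning on $\sF_{\tau_k}$ and using step (1) with
$T=t_2\wedge(\tau_k+h)$, we get
$$
\mE\int_{\tau_k\wedge t_2}^{\tau_{k+1}\wedge t_2}|f(t,X_t)|\dif t
\leq C(t_2-s)^\theta\|f\|_{\mL^p(s,t_2)}\mP(\tau_k<t_2).
$$
Summing over $k$ proves \eqref{EK}.
\end{proof}

We can now prove our first main result.

\begin{theorem}\label{Main}
Assume {\bf (H$_A^\omega$)}, {\bf (H$_B$)} and \eqref{D}. For every
$(s,x)\in\mR_+\times\mR^d$, the set $\Gamma^\sL_{s,x}$ consists of exactly one
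probability measure. It satisfies \eqref{EK} for every $p>p_0$, and thus for every
$p>\frac d\alpha+1$ when $m=0$.
\end{theorem}
\begin{proof}
The last assertion is Theorem \ref{Kry}. Fix $p>p_0\vee\frac d{\beta_0}$.

(Uniqueness) Let $\mP_1,\mP_2\in\Gamma^\sL_{s,x}$ and $T=s+h_1$. By Theorem \ref{Kry},
the functionals $f\mapsto\mE^{\mP_i}\int_s^Tf(t,X_t)\dif t$ are continuous on
$\mL^p(s,T)$. At $f=(\p_t+\sL_t)u$ with $u\in\mU(s,T)$, both equal $-u(s,x)$. By
Theorem \ref{Dense} they coincide. By right continuity, $X_t$ has the same law under
$\mP_1$ and $\mP_2$ for $t\in[s,s+h_1)$. This holds for every starting point, and $h_1$
does not depend on that point. By conditioning and induction on $n$, the laws of
$(X_{t_1},\dots,X_{t_n})$ agree whenever $s=t_0<t_1<\dots<t_n$ have gaps less than
$h_1$. Hence $\mP_1=\mP_2$.

(Existence) Let $\varpi_n$ have a smooth density supported in $D_{1/n}$. The
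characteristics of $\sL^{\varpi_n}$ are the mollifications of those of $\sL$, so (S3)
provides $\mP_n\in\Gamma^{\sL^{\varpi_n}}_{s,x}$. By (S2) we may assume that
$\mP_n\to\mP$ weakly. Fix $T>s$. By Theorem \ref{Kry}, for large $n$,
\begin{align}\label{Kn}
\mE^{\mP_n}\int_s^T|f(t,X_t)|\dif t\leq C_T\|f\|_{\mL^p(s,T)}.
\end{align}
This passes to $\mP$ for $f\in C_c$, and then for all Borel $f$.

Let $\varphi\in C_c^\infty(\mR^d)$, $F:=\sL_t\varphi$ and
$F_n:=\sL^{\varpi_n}_t\varphi$. Since
$|\sL_{t,x-z}\varphi(x)-\sL_{t,x-z}\varphi(x-z)|\preceq|z|$, we have
$|F_n-F*\varpi_n|\preceq1/n$. So the $F_n$ are uniformly bounded and converge to $F$ in
$L^p_{loc}$. Let $s\leq t_1<t_2\leq T$, and let $Y$ be a bounded continuous function of
finitely many $X_r$ with $r\leq t_1$. We have
\begin{align}\label{Mn}
\mE^{\mP_n}\Big[Y\Big(\varphi(X_{t_2})-\varphi(X_{t_1})
-\int_{t_1}^{t_2}F_n(t,X_t)\dif t\Big)\Big]=0.
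\end{align}
By tightness, choose $R$ so that the probability of leaving $D_R$ before $T$ is small
under $\mP$ and all $\mP_n$. Then choose a continuous $\tilde F$ with
$\|\tilde F\|_\infty\leq\|F\|_\infty$ which is close to $F$ in $L^p([s,T]\times D_R)$. By
\eqref{Kn}, replacing $F_n$ by $\tilde F$ in \eqref{Mn} causes an arbitrarily small error
for large $n$, and so does replacing $F$ by $\tilde F$ under $\mP$. With $\tilde F$ the
expectations converge. Hence \eqref{Mn} holds for $(\mP,F)$, and
$\mP\in\Gamma^\sL_{s,x}$.
\end{proof}

Taking $m=0$ and $\kappa=1$ removes the a priori restriction on solutions in
\cite[Corollary 4.7]{CZ}.

\begin{corollary}
Let $L$ and $\bar L$ be independent strictly stable processes of indices
$\alpha>\bar\alpha$, with $L$ nondegenerate. Let $\sigma$ be bounded, uniformly
continuous and uniformly nondegenerate, and let $\bar\sigma$ be bounded and Borel. Then
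all weak solutions of
$$
\dif X_t=\sigma(X_{t-})\dif L_t+\bar\sigma(X_{t-})\dif\bar L_t,\quad X_0=x,
$$
have the same law, and they satisfy \eqref{EK} for every $p>\frac d\alpha+1$.
\end{corollary}

\section{Non-uniqueness of martingale solutions}

In this section $\nu(\dif y)=c_{d,\alpha}|y|^{-d-\alpha}\dif y$, normalized by
$\int(1-\cos(\xi\cdot y))\nu(\dif y)=|\xi|^\alpha$. In all the examples the coefficients
are independent of time, $b=0$, $B=0$, the matrix $\sigma$ is orthogonal, and $\kappa$ is
even in $y$ with $\frac12\leq\kappa\leq\frac32$. Thus \eqref{ND} and {\bf (H$_B$)} hold,
and martingale solutions exist by (S3). Here is our second main result.

\begin{theorem}\label{Sharp}
Let $d\geq1$ and $\alpha\in(0,2)$, and let $\omega$ be any modulus for which \eqref{D}
fails.
\begin{enumerate}[(i)]
\item There is an operator satisfying {\bf (H$_A^\omega$)}, with $m=0$ and $\sigma=\mI$,
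such that for every $x$ and every $\mP\in\Gamma^\sL_{0,x}$ the measure
$\int_0^1\mP(X_t\in\cdot)\dif t$ is singular with respect to the Lebesgue measure. In
particular, no solution satisfies \eqref{EK} for any $p<\infty$.
\item There is an operator satisfying {\bf (H$_A^\omega$)} such that $\Gamma^\sL_{0,x}$
has at least two elements for every $x\in\mR^d$. One can take $m=1$ and $\sigma=\mI$. If
$d\geq2$, one can instead take $m=0$ and a uniformly continuous field of rotations
$\sigma$.
\item There is an operator with $m=0$, $\sigma=\mI$ and a jointly continuous kernel
satisfying
$$
|\kappa(x,y)-\kappa(x',y)|\leq C\big|\log|x-x'|\big|^{-1/2},\qquad0<|x-x'|\leq\tfrac12,
$$
such that $\Gamma^\sL_{0,x}$ has at least two elements for every $x\in\mR^d$.
\end{enumerate}
\end{theorem}

\subsection{Kernels and Riesz products}
For a real even $q\in C_c^\infty(\mR^d\setminus\{0\})$, let $W_q$ be the inverse Fourier
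transform of $|\xi|^\alpha q(\xi)$, and put
$\Phi_q(y):=-c_{d,\alpha}^{-1}|y|^{d+\alpha}W_q(y)$. Since $W_q$ is an even Schwartz
function with integral zero, scaling gives
\begin{align}\label{Symb}
\int(1-\cos(\xi\cdot y))\Phi_q(Ny)\nu(\dif y)=|\xi|^\alpha q(\xi/N),\quad N>0.
\end{align}
Moreover,
\begin{align}\label{PhiB}
|\Phi_q(y)|+|y||\nabla\Phi_q(y)|\leq C_q\big(|y|\wedge|y|^{-1}\big),
\end{align}
where $C_q$ is controlled by the support of $q$ and finitely many of its derivatives.
For $j\geq1$ put
$$
N_j:=8^j,\qquad\phi_j(y):=(N_j|y|)\wedge(N_j|y|)^{-1},\qquad
\text{so that }\sum_j\phi_j\leq3.
$$
Fix a smooth even function $M$ on $\mR$ which equals $1$ for
$\frac34\leq|\xi|\leq\frac54$ and vanishes unless $\frac12<|\xi|<\frac32$. Let
$\Phi:=\Phi_{M(|\cdot|)}$.

Let $\mT:=\mR/2\pi\mZ$, with variable $s$ and normalized Lebesgue measure $\lambda$. On
$\mT$, let $\cD$ and $M_j$ be the Fourier multipliers $|\xi|^\alpha$ and $M(\xi/N_j)$.
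Let $\sP_j$ be the set of continuous functions of period $2\pi/N_j$. Given
$\eps_l\in[0,\frac12]$, $l\geq1$, put
$$
w_l(s):=\cos(N_ls),\qquad P_{j,n}:=\prod_{j<l\leq n}(1+\eps_lw_l).
$$
An integer has at most one representation $\sum_ld_lN_l$ with $|d_l|\leq2$. It follows
that the $P_{j,n}\lambda$ are probability measures which converge weakly as
$n\to\infty$. The limit $\mu_j$ has period $2\pi/N_{j+1}$, and for distinct $l,l'>j$,
\begin{align}\label{Mom}
\mu_j(w_l)=\tfrac12\eps_l,\qquad\mu_j(w_lw_{l'})=\tfrac14\eps_l\eps_{l'},\qquad
\mu_j(w_l^2)=\tfrac12.
\end{align}
For $j<n$ we have $\mu_j=P_{j,n-1}\mu_{n-1}$, where $P_{j,n-1}$ has mean $1$ and degree
at most $N_n/7$. Hence
\begin{align}\label{Cons}
\mu_j(g)=\mu_{n-1}(g),\qquad g\in\sP_n,\ j<n.
\end{align}
The construction rests on the identities
\begin{align}\label{Key}
M_j(w_jg)=\lambda(g)w_j,\qquad M_j(w_jP_{0,j}g)=\lambda(g)w_jP_{0,j-1},\qquad
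g\in\sP_{j+1}.
\end{align}
To see the second, write $w_jP_{0,j}=w_jP_{0,j-1}+\eps_jw_j^2P_{0,j-1}$. On the spectrum
of the first term, $|\xi|/N_j\in[\frac67,\frac87]$. On that of the second,
$|\xi|/N_j\in[0,\frac17]\cup[\frac{13}7,\frac{15}7]$. A nonconstant Fourier mode of $g$
moves both into $|\xi|/N_j\geq8-\frac{15}7$. The first identity is the case where all
$\eps_l$ vanish.

We also need continuous functions which distinguish $\mu_j$ from $\lambda$. For a finite
set $I$ of indices with $V_I:=\sum_{l\in I}\eps_l^2>0$, put
$$
Z_I:=\frac2{V_I}\sum_{l\in I}\eps_lw_l,\qquad G_I:=(Z_I\vee0)\wedge1.
$$
We have $\lambda(Z_I^2)=2/V_I$ and, by \eqref{Mom}, $\mu_j((Z_I-1)^2)\leq2/V_I$ for
$j<\min I$. Thus
\begin{align}\label{Det}
\lambda(G_I)\leq\sqrt{2/V_I},\qquad\mu_j(1-G_I)\leq\sqrt{2/V_I},\qquad j<\min I.
\end{align}
Moreover $G_I\in\sP_{\min I}$, and its Lipschitz constant is at most $N_{\max I}$ if
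$V_I\geq2$.

\subsection{A criterion for non-uniqueness}

\begin{lemma}\label{LeNon}
Suppose that the $\eps_j$ are not all zero. For $j\geq1$, let $g_j\in\sP_{j+1}$, and let
$H_j:\mT\times\mR^d\to\mR$ be continuous and even in $y$. Assume that
\begin{enumerate}[(a)]
\item $\lambda(g_j)=0$ and $\mu_j(g_j)=\eps_j$;
\item $\int(1-\cos(\xi y_1))H_j(s,y)\nu(\dif y)=|\xi|^\alpha M(\xi/N_j)g_j(s)$ for
$\xi\in\mR$;
\item $|H_j(s,y)|+2\|g_j\|_\infty|\Phi(N_jy)|\leq\frac16\phi_j(y)$.
\end{enumerate}
Let $\sL$ be the operator with $\sigma=\mI$ and kernel
$k(x,y):=1-\sum_jw_j(x_1)H_j(x_1,y)$. Then $\Gamma^\sL_{0,x}$ has at least two elements
for every $x\in\mR^d$.
\end{lemma}
\begin{proof}
We proceed in three steps.

(1) Put $c_{j,n}:=\eps_j-\lambda(g_jP_{j,n})$ for $j\leq n$. By (a),
$|c_{j,n}|\leq2\|g_j\|_\infty$ and $c_{j,n}\to0$ as $n\to\infty$. For $\iota\in\{0,1\}$,
let $\sL^{\iota,n}$ be the operator with kernel
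$$
k^{\iota,n}(x,y):=1-\sum_{j\leq n}w_j(x_1)\big[H_j(x_1,y)+\iota c_{j,n}\Phi(N_jy)\big].
$$
By (c), $\frac12\leq k^{\iota,n}\leq\frac32$, and
$\sup_x|k^{\iota,n}(x,y)-k(x,y)|\to0$ for each $y$. Thus
$\sL^{\iota,n}\varphi\to\sL\varphi$ uniformly for $\varphi\in C_c^\infty$, and
$\sL\varphi$ is bounded and continuous. By (S3), choose
$\mP^{\iota,n}\in\Gamma^{\sL^{\iota,n}}_{0,x}$. By (S2), a subsequence converges to some
$\mP^\iota$, and $\mP^\iota\in\Gamma^\sL_{0,x}$. We shall show that $\mP^0\neq\mP^1$.

(2) Fix $\iota$ and $n$. By (b) and \eqref{Symb}, $\sL^{\iota,n}$ acts on smooth periodic
functions of $s=x_1$ as
$$
Lf=-\cD f+\sum_{j\leq n}w_j(g_j+\iota c_{j,n})M_j\cD f.
$$
This is a bounded perturbation of $-\cD$ on $C(\mT)$, and it satisfies the positive
maximum principle. Its closure therefore generates a Markov semigroup $T_t$ on $C(\mT)$,
with core $C^\infty(\mT)$. Applying the martingale property to $T_{t-r}f$, we get
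$\mE^{\mP^{\iota,n}}f(X^1_t)=T_tf(x_1)$.

Let $P:=1$ if $\iota=0$, and $P:=P_{0,n}$ if $\iota=1$. We claim that
\begin{align}\label{Inv}
\sum_{j\leq n}M_j\big(w_j(g_j+\iota c_{j,n})P\big)=P-1.
\end{align}
For $\iota=0$, each term vanishes by \eqref{Key} and (a). For $\iota=1$, the function
$(g_j+c_{j,n})P_{j,n}$ belongs to $\sP_{j+1}$ and has mean $\eps_j$. By \eqref{Key}, the
$j$th term equals $\eps_jw_jP_{0,j-1}=P_{0,j}-P_{0,j-1}$, and the sum telescopes. Since
$M_j$ is symmetric, \eqref{Inv} gives $\lambda(P\,Lf)=-\lambda(\cD f)=0$ for smooth $f$.
So $P\lambda$ is invariant for $T_t$.

(3) The image of $\nu$ under $y\mapsto y_1$ is $c_{1,\alpha}|y_1|^{-1-\alpha}\dif y_1$.
Since $k^{\iota,n}\geq\frac12$, the jump kernel of $L$ on $\mT$ dominates $c\lambda$,
where $c>0$ depends only on $\alpha$. So $L'f:=Lf-c(\lambda(f)-f)$ also satisfies the
positive maximum principle and generates a Markov semigroup $T'_t$. By Duhamel's formula,
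$T_tf-\e^{-ct}T'_tf$ is a constant function. Hence
$\mathrm{osc}\,T_tf\leq\e^{-ct}\mathrm{osc}\,f$, and by invariance
$$
|T_tf(x_1)-\lambda(Pf)|\leq\e^{-ct}\mathrm{osc}\,f.
$$
Take $f=w_j$ with $\eps_j>0$, and let $n\to\infty$ along the subsequence. We obtain
$$
\big|\mE^{\mP^\iota}w_j(X^1_t)-\tfrac12\iota\eps_j\big|\leq2\e^{-ct},\qquad
t>0,\ \iota=0,1.
$$
For large $t$ this shows that $\mP^0\neq\mP^1$.
\end{proof}

\subsection{Proof of Theorem \ref{Sharp}}
The failure of \eqref{D} means that $\sum_j\omega(1/N_j)^2=\infty$. By concavity,
\begin{align}\label{Conc}
\omega(1/N_j)(1\wedge N_jr)\leq\omega(r),\qquad r\geq0.
\end{align}

\begin{proof}[Proof of (i)]
Let $\eps_j:=\eta\,\omega(1/N_j)$ and
$\kappa(x,y):=1-\sum_j\eps_jw_j(x_1)\Phi(N_jy)$. For small $\eta>0$, \eqref{PhiB} and
\eqref{Conc} give $|\kappa-1|\leq\frac12$ and {\bf (H$_A^\omega$)}. Let
$\mP\in\Gamma^\sL_{0,x}$, and define a probability measure on $\mT$ by
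$\mathfrak m(f):=\mE\int_0^1f(X^1_t)\dif t$. For a trigonometric polynomial $f$ with mean
zero, the martingale property for $\cD^{-1}f$ gives
$$
\Big|\mathfrak m(f)-\sum_i\eps_i\mathfrak m(w_iM_if)\Big|\leq2\|\cD^{-1}f\|_\infty.
$$
Let $v\in\{1,w_1,\dots,w_{j-1}\}$. For $f=w_jv$ we have $M_if=1_{i=j}f$, and for
$f=(2w_j^2-1)v$ all the $M_if$ vanish. Hence
$$
\mathfrak m(w_jv)=\eps_j\mathfrak m(w_j^2v)+O(N_j^{-\alpha})
=\tfrac12\eps_j\mathfrak m(v)+O(N_j^{-\alpha}).
$$
It follows that
$\mathfrak m\big((w_j-\frac12\eps_j)(w_l-\frac12\eps_l)\big)=O(N_j^{-\alpha})$ for
$l<j$. With $I=\{1,\dots,n\}$, as $n\to\infty$,
$$
\mathfrak m\big((Z_I-1)^2\big)\preceq V_I^{-2}\Big(V_I+\sum_jjN_j^{-\alpha}\Big)\to0,
\qquad\lambda(Z_I^2)=2/V_I\to0.
$$
Along a subsequence, $Z_I\to1$ $\mathfrak m$-almost everywhere and $Z_I\to0$
$\lambda$-almost everywhere. Thus $\mathfrak m$ is singular, and so is the occupation
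measure on $\mR^d$.
\end{proof}

We prove (iii) before (ii), since it is simpler.

\begin{proof}[Proof of (iii)]
Let $j_0\geq256$. For $j<j_0$ put $\eps_j=0$ and $g_j=0$. For $j\geq j_0$ put
$\eps_j:=8j^{-1/2}$ and $I_j:=\{j+1,\dots,2j\}$, so that $V_{I_j}\geq32$, and define
$$
g_j:=\eps_j\frac{G_{I_j}-\lambda(G_{I_j})}{\mu_j(G_{I_j})-\lambda(G_{I_j})}.
$$
By \eqref{Det} the denominator is at least $\frac12$, so $\|g_j\|_\infty\leq2\eps_j$.
With $H_j(s,y):=g_j(s)\Phi(N_jy)$, conditions (a) and (b) of Lemma \ref{LeNon} hold, and
(c) holds if $j_0$ is large. Take $\kappa=k$. The series converges uniformly because
$\eps_j\to0$, so $\kappa$ is jointly continuous. The function $w_jg_j$ has Lipschitz
constant at most $4\eps_jN_{2j}$. Hence, for $r=|x-x'|\leq\frac12$,
$$
|\kappa(x,y)-\kappa(x',y)|\preceq\sup_jj^{-1/2}(1\wedge64^jr)\preceq|\log r|^{-1/2},
$$
as one sees by distinguishing $64^j\leq r^{-1/2}$ from $64^j>r^{-1/2}$.
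\end{proof}

\begin{proof}[Proof of (ii)]
For a general $\omega$, the functions $G_I$ oscillate too fast to be placed in $\kappa$.
We store all of them in one continuous function $a$, from which the kernel recovers them.

(1) Let $\eta_n>0$, $n\geq1$, satisfy $\eta_n\omega(1)\leq\frac12$; they will be chosen
in step (3). Since \eqref{D} fails, we can find $1=J_0<J_1<\cdots$ such that, with
$$
I_n:=\{j:J_{n-1}<j<J_n\},\qquad\eps_j:=\eta_n\omega(1/N_j)\ \ (j\in I_n),\qquad
\eps_{J_n}:=0\ \ (n\geq0),
$$
we have $V_{I_n}\geq10^5$. Writing $w^\pm$ for the positive and negative parts of $w$,
put
$$
E_n:=w^-_{J_{n-1}}\,G_{I_n}\,w^+_{J_n}.
$$
Then $E_n\in\sP_{J_{n-1}}$, $0\leq E_n\leq1$, $E_nE_{n+1}=0$, and $E_n$ has Lipschitz
constant at most $3N_{J_n}$. We claim that
\begin{align}\label{En}
\lambda(E_{n+1})\leq\tfrac1{200},\qquad
\mu_{J_n}(E_{n+1})\geq\tfrac1{16}-\tfrac1{200}.
\end{align}
Indeed, $\mu_{J_n}$ and $w_{J_{n+1}}$ are invariant under the shift by
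$\pi/(2N_{J_n})$. The average of $w^-_{J_n}$ over four successive shifts is
$\frac14(|\cos(N_{J_n}s)|+|\sin(N_{J_n}s)|)\geq\frac14$. Using
$w^+\geq\frac12(w+w^2)$ and \eqref{Mom}, we get
$$
\mu_{J_n}(w^-_{J_n}w^+_{J_{n+1}})\geq\tfrac14\mu_{J_n}(w^+_{J_{n+1}})\geq\tfrac1{16}.
$$
Now \eqref{En} follows from \eqref{Det}.

(2) Let $\delta:=10^{-3}$, and define continuous functions on $\mT$ by
$$
a:=\sum_{l\geq1}(-\delta)^lE_l,\qquad a_n:=\sum_{1\leq l<n}(-\delta)^lE_l.
$$
For $j\in I_n$, the Lipschitz constant of $a_n$ is at most $N_j$. Moreover,
$$
(-\delta)^{-n-1}(a-a_n)=-\delta^{-1}E_n+E_{n+1}+r_n,\qquad
r_n\in\sP_{J_{n+1}},\quad|r_n|\leq2\delta.
$$
Fix $F\in C_b^\infty(\mR)$ with $F=0$ on $(-\infty,2\delta]$ and $|F(v)-v|\leq4\delta$
on $[-2\delta,2]$. Then
$$
f_n:=F\big((-\delta)^{-n-1}(a-a_n)\big)=F(E_{n+1}+r_n).
$$
This is clear where $E_n=0$. Where $E_n>0$ we have $E_{n+1}=0$, and both sides vanish.
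Consequently $f_n\in\sP_{J_n}$ and $|f_n-E_{n+1}|\leq6\delta$. By \eqref{En},
$$
\mu_{J_n}(f_n)-\lambda(f_n)\geq\tfrac1{16}-\tfrac1{100}-12\delta>\tfrac1{32}.
$$
Define
$$
F_n(v):=\frac{F((-\delta)^{-n-1}v)-\lambda(f_n)}{\mu_{J_n}(f_n)-\lambda(f_n)},\qquad
g_j:=\eps_jF_n(a-a_n)\ \ (j\in I_n),
$$
and put $g_j=0$ and $H_j=0$ for $j\in\{J_0,J_1,\dots\}$. For $j\in I_n$ we have
$g_j\in\sP_{J_n}\subset\sP_{j+1}$. Condition (a) of Lemma \ref{LeNon} follows from
\eqref{Cons} and $\mu_{J_n-1}=\mu_{J_n}$. Note that each $C^k_b$-norm of $F_n$ is bounded
in terms of $n$ and $k$ alone, whatever the sequences $(\eta_l)$ and $(J_l)$ are.

(3) For the first example, take $m=1$, $\sigma=\mI$, $a_x:=a(x_1)$ and
$$
\kappa(x,v,y):=1-\sum_n\sum_{j\in I_n}\eps_jw_j(x_1)F_n(v-a_n(x_1))\Phi(N_jy),\qquad
v\in\mR.
$$
Then $\kappa(x,a_x,y)$ is the kernel $k$ of Lemma \ref{LeNon} with
$H_j(s,y):=g_j(s)\Phi(N_jy)$, and (b) holds by \eqref{Symb}.

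For the second example, let $d\geq2$ and $m=0$. Let $O_v$ be the rotation by the angle
$v$ in the plane of the first two coordinates. Choose a smooth even function $\zeta$ on
$\mS^{d-1}$ which equals $1$ where $|\xi_1|\geq\frac12$ and $0$ where
$|\xi_1|\leq\frac14$, and put
$$
q_n(\xi):=M(|\xi|)\,\zeta(\xi/|\xi|)\,F_n(\arctan(\xi_2/\xi_1)).
$$
Then $q_n\in C_c^\infty(\mR^d\setminus\{0\})$ is even, and $q_n(rO_ve_1)=M(r)F_n(v)$ for
$r\in\mR$ and $|v|\leq1$, where $e_1=(1,0,\dots,0)$. Define
$$
\sigma_x:=O_{-a(x_1)},\qquad
\kappa(x,y):=1-\sum_n\sum_{j\in I_n}\eps_jw_j(x_1)
\Phi_{q_n}\big(N_jO_{-a_n(x_1)}y\big).
$$
Since $\nu$ is rotation invariant, the operator with coefficients $(\sigma,\kappa)$ is
the operator with coefficients $(\mI,\kappa(x,\sigma_x^{-1}y))$. The latter kernel is
the kernel $k$ of Lemma \ref{LeNon} with
$$
H_j(s,y):=\eps_j\Phi_{q_n}\big(N_jO_{a(s)-a_n(s)}y\big),\qquad j\in I_n.
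$$
By \eqref{Symb} and rotation invariance, the left side of (b) equals
$\eps_j|\xi|^\alpha q_n(\xi O_{a(s)-a_n(s)}e_1/N_j)$. Since $|a-a_n|\leq1$, (b) holds.

It remains to choose $\eta_n$. In both examples, by \eqref{PhiB} and step (2), there are
constants $C_n\geq1$ depending only on $n,d,\alpha$ with the following properties for
$j\in I_n$. The $j$th summand of $\kappa$, its Lipschitz constant in $v$, and the left
side of (c) are at most $C_n\eps_j\phi_j(y)$. The Lipschitz constant of that summand in
$x$ is at most $C_n\eps_jN_j\phi_j(y)$. By \eqref{Conc}, its increment between $x$ and
$x'$ is then at most $2C_n\eta_n\omega(|x-x'|)\phi_j(y)$. Since $C_n$ does not depend on
$(\eta_l)$, we may take
$$
\eta_n:=\frac1{6C_n(1+\omega(1))}.
$$
Then (c) holds. As $\sum_j\phi_j\leq3$, we have $|\kappa-1|\leq\frac12$, and $\kappa$ has
modulus $\omega$ in $x$ and is Lipschitz in $v$. The function $a$ is continuous and
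periodic, hence uniformly continuous. So {\bf (H$_A^\omega$)} holds, and
Lemma \ref{LeNon} completes the proof.
\end{proof}

\end{document}
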